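\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\KL}{KL}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{corr}[prop]{Corollary}

\title{Bernoulli property and isomorphism theorem\\ for negatively associated point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

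\begin{document}
\maketitle

\begin{abstract}
Negative association is a general notion of repulsion, satisfied for instance by determinantal point processes. We prove that every non-empty stationary negatively associated point process on $\R^d$ is isomorphic to the Poisson process: it is the image of a Poisson process by an invertible map commuting with translations. Nothing is assumed about moments, intensity functions or decay of correlations. This follows from a theorem on random fields: every stationary negatively associated field on $\Z^d$, or on any countably infinite amenable group, is isomorphic to a Bernoulli shift. Results of this kind were known for determinantal and strongly Rayleigh processes. The proof combines an inequality for two arbitrary events under negative association with a self-improvement argument across scales. It also gives a law of large numbers that is uniform over all Lipschitz functionals. The theorem fails for positive association, and it fails on some non-amenable groups.
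\end{abstract}

\section{Introduction}

Negative association (NA) \cite{AS,JP} requires that increasing functions of disjoint groups of variables be negatively correlated. For a spatial point process, it says that an excess of points in one region makes points less likely elsewhere \cite{LSY}. The best known examples are determinantal point processes (DPPs) with a hermitian kernel \cite{Ghosh,Lyons} and, on a discrete space, strongly Rayleigh measures \cite{BBL}. A basic question is how much asymptotic independence follows from this sign condition alone. Poinas, Delyon and Lavancier \cite{PDL} bounded the $\alpha$-mixing coefficients of an associated point process by means of its pair correlation and deduced a central limit theorem. Alishahi, Barzegar and Zamani \cite{ABZ} proved that binary NA fields with summable covariances have a trivial tail.

In this paper we answer the question, up to isomorphism, for all stationary NA processes. The strongest mixing property that is invariant under isomorphism is the Bernoulli property, which means that the process is an invertible and translation equivariant recoding of independent noise. It is strictly stronger than the Kolmogorov property \cite{Kalikow}, including for point processes \cite{Bjorklund}. Lyons and Steif \cite{LS} established it for stationary DPPs on $\Z^d$ (see also \cite{ST}), Lyons and Thom \cite{LT} on amenable groups, and Osada \cite{Osada} for DPPs on $\R^d$ with a translation invariant kernel. A recent preprint \cite{OpenAI} shows that invariant strongly Rayleigh processes on any countable group are factors of i.i.d.\ fields, which gives the Bernoulli property when the group is amenable. These classes have an algebraic structure and are stable under conditioning. The NA class has neither feature \cite{Pemantle}, while the classical criteria for the Bernoulli property compare conditional distributions.

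Our starting point, in Section~\ref{sec:NA}, is a consequence of NA that involves no conditioning (Theorem~\ref{th:compare}). Cut a window into blocks and take two arbitrary events whose probabilities are not exponentially small in the number of blocks. Then the first event contains a configuration that lies below a configuration of the second one on a fixed proportion of the blocks. If the two configurations have about the same number of points in these blocks, they almost coincide there.

In Section~\ref{sec:fields} we turn this partial agreement into an agreement on almost the whole window. We consider the largest normalized Hamming distance $\Delta$ that can separate, asymptotically, two sets of typical configurations whose probabilities are not exponentially small. An entropy argument shows that two configurations which agree on some blocks can be completed on the other blocks at a cost $\Delta$ per site. This leads to $\Delta\leq 7\Delta/8$, so that $\Delta=0$ (Theorem~\ref{th:conc}). This conclusion is a form of the almost blowing-up property, whose link with Bernoulli shifts is due to Marton and Shields \cite{MS}, and the completion uses the sequential coupling of Marton \cite{Marton}. With the theory of Ornstein and Weiss \cite{OW} we obtain our main result: every stationary NA random field on a countably infinite amenable group is Bernoulli (Theorem~\ref{th:main}).

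Section~\ref{sec:PP} deals with point processes. We show that all non-empty stationary NA point processes on $\R^d$ are isomorphic to the Poisson process (Theorem~\ref{th:PP}), and that they satisfy a law of large numbers uniformly over Lipschitz functionals (Corollary~\ref{cor:LLN}). We then discuss the assumptions. NA cannot be replaced by positive association or by pairwise negative correlation, and amenability cannot be removed (Proposition~\ref{prop:T}).

\section{Negative association and comparable configurations}\label{sec:NA}

\subsection{Notation}

Unless otherwise stated, $\Gamma$ is a countably infinite amenable group with identity $e$. Only $\Gamma=\Z^d$ is needed for point processes. For $K\subset\Gamma$ finite and $\delta>0$, a non-empty finite set $W\subset\Gamma$ is $(K,\delta)$-invariant if $|KW\setminus W|\leq\delta|W|$. A property holds \emph{for $W$ large} if, for some $(K,\delta)$, it holds for all $(K,\delta)$-invariant sets. Limits as $W\to\infty$ are understood in the same sense. In particular $|W|\to\infty$.

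A \emph{tiling} is a partition of $\Gamma$ into finite sets, the tiles, each of which is a right translate of one of finitely many sets, the shapes. For every $(K,\delta)$ there is a tiling whose shapes are all $(K,\delta)$-invariant \cite{DHZ}. On $\Z^d$ one can take the translates of a large cube. For a fixed tiling, the tiles contained in $W$ cover all but $o(|W|)$ sites of $W$. Indeed, an uncovered site $g$ satisfies $SS^{-1}g\not\subset W$ for some shape $S$.

A \emph{random field} is a family $Y=(Y_{g,j})_{g\in\Gamma,\,j\in J}$ of real random variables, where $J$ is a finite set. It is stationary if its law is invariant under the shifts $(k\cdot y)_{g,j}:=y_{gk,j}$, $k\in\Gamma$. We call it \emph{finite-valued} if all its variables belong to $\{0,\dots,q\}$ for some integer $q\geq1$. Its law $\mu$ is then a measure on $\A^\Gamma$, where $\A:=\{0,\dots,q\}^J$, and we put $Q:=q|J|$. We write $x_W$ for the restriction of a configuration $x$ to $W$, and $\mu_W$ for the law of $Y_W$.

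Configurations are ordered coordinatewise. For $x,y\in\A^W$, let
$$s(x):=\sum_{g\in W}\sum_{j\in J}x_{g,j},\qquad \dist(x,y):=|\{g\in W:x_g\neq y_g\}|.$$
The order and the distance are related by
\begin{equation}\label{eq:order}
x\leq y\quad\Longrightarrow\quad\dist(x,y)\leq s(y)-s(x).
\end{equation}
Lipschitz functions refer to this distance, and $\dist(E,E')$ is the smallest distance between a point of $E$ and a point of $E'$. For probability measures $\nu,\nu'$ on $\A^W$, the transport distance $\Tr(\nu,\nu')$ is the minimum of the expected distance over all couplings. By Kantorovich duality it is also the maximum of $\nu(f)-\nu'(f)$ over $1$-Lipschitz functions $f$.

Finally, $H$ is the Shannon entropy and $\KL(\cdot\|\cdot)$ is the relative entropy, with natural logarithms. The entropy of a stationary measure $\mu$ on $\A^\Gamma$ is $h(\mu):=\lim_{W\to\infty}H(\mu_W)/|W|$. For $\epsilon>0$, we define the set of typical configurations
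$$T_\epsilon(W):=\big\{x\in\A^W:\ \mu_W(x)\leq e^{-(h(\mu)-\epsilon)|W|}\big\}.$$
If $\mu$ is ergodic, the Shannon--McMillan theorem \cite{Kieffer} gives
\begin{equation}\label{eq:SM}
\lim_{W\to\infty}\mu_W(T_\epsilon(W))=1\qquad\text{for all }\epsilon>0.
\end{equation}

\subsection{Negative association}

Throughout, ``increasing'' and ``decreasing'' are meant in the weak sense.

\begin{defin}
A family of real random variables is NA if $\cov(F_1,F_2)\leq0$ whenever $F_1$ and $F_2$ are bounded increasing functions of two disjoint finite subfamilies.
\end{defin}

This property is preserved when an increasing function is applied to each variable. By induction, bounded non-negative functions $F_1,\dots,F_m$ of pairwise disjoint finite subfamilies, all increasing or all decreasing, satisfy
\begin{equation}\label{eq:prod}
\E[F_1\cdots F_m]\leq\E[F_1]\cdots\E[F_m].
\end{equation}
Two standard consequences, Hoeffding's inequality and ergodicity, are recalled in Lemma~\ref{lem:basic}. Moreover, if $U$ is an increasing event and $D$ is a decreasing event, depending on disjoint finite subfamilies, then
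\begin{equation}\label{eq:glue}
\PP(U\cap D)\geq\PP(U)\PP(D).
\end{equation}
Unlike a bound on a mixing coefficient, \eqref{eq:glue} has no additive error and remains informative for very rare events. The next theorem exploits this. It does not require stationarity.

\begin{theo}\label{th:compare}
Let $\mu$ be the law of a finite-valued NA field. Let $\Lambda_1,\dots,\Lambda_m$ be disjoint non-empty subsets of a finite set $W$, each with at most $V$ sites. Write $\Lambda_I:=\bigcup_{i\in I}\Lambda_i$ for $I\subset[m]:=\{1,\dots,m\}$, and $\Lambda:=\Lambda_{[m]}$. If $E,E'\subset\A^W$ satisfy
$$\mu_W(E)\,\mu_W(E')>\exp\Big(-\frac{|\Lambda|}{8V}\Big),$$
then there exist $x\in E$, $x'\in E'$ and $C\subset[m]$ such that $|\Lambda_C|\geq|\Lambda|/8$ and $x\leq x'$ on $\Lambda_C$.
\end{theo}

\begin{proof}
For $B\subset[m]$, consider the events
\begin{align*}
U_B&:=\{z\in\A^W:\ x\leq z\text{ on }\Lambda_B\text{ for some }x\in E\},\\
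D_B&:=\{z\in\A^W:\ z\leq x'\text{ on }\Lambda\setminus\Lambda_B\text{ for some }x'\in E'\}.
\end{align*}
The first is increasing and contains $E$. The second is decreasing and contains $E'$. They depend on disjoint sets of sites, so \eqref{eq:glue} gives $\mu_W(U_B\cap D_B)\geq\mu_W(E)\mu_W(E')$. Averaging over $B$, we find a configuration $z$ such that the family $\mathcal B:=\{B:z\in U_B\cap D_B\}$ satisfies
\begin{equation}\label{eq:many}
2^{-m}|\mathcal B|>\exp(-|\Lambda|/(8V)).
\end{equation}
Fix $B'\in\mathcal B$. If $B$ is a uniform random subset of $[m]$, then $|\Lambda_{B\triangle B'}|$ is a sum of independent variables, the $i$th being uniform on $\{0,|\Lambda_i|\}$. Since $\sum_i|\Lambda_i|^2\leq V|\Lambda|$, Hoeffding's inequality yields
$$\PP\big(|\Lambda_{B\triangle B'}|\leq|\Lambda|/4\big)\leq\exp(-|\Lambda|/(8V)).$$
By \eqref{eq:many}, some $B\in\mathcal B$ therefore satisfies $|\Lambda_{B\triangle B'}|>|\Lambda|/4$. Exchanging $B$ and $B'$ if necessary, the set $C:=B\setminus B'$ satisfies $|\Lambda_C|\geq|\Lambda|/8$. As $z\in U_B\cap D_{B'}$, there are $x\in E$ and $x'\in E'$ with $x\leq z\leq x'$ on $\Lambda_C$.
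\end{proof}

\subsection{The Bernoulli property}

Two probability preserving actions of a group are isomorphic if there is a measure preserving bijection between them, defined up to null sets, that commutes with the actions. An action of $\Gamma$, or a stationary field, is \emph{Bernoulli} if it is isomorphic to the shift of an i.i.d.\ family indexed by $\Gamma$. The common law of this family is an arbitrary law on $\R$, so that infinite entropy is allowed.

For stationary measures $\mu,\nu$ on $\A^\Gamma$, Ornstein's distance $\bar d(\mu,\nu)$ is the smallest probability of a disagreement at the site $e$ under a stationary coupling. We have
\begin{equation}\label{eq:dbar}
\bar d(\mu,\nu)\leq\limsup_{W\to\infty}\Tr(\mu_W,\nu_W)/|W|.
\end{equation}
To see this, extend an optimal coupling on $W$ to a coupling of $\mu$ and $\nu$, average its shifts by the elements of $W$, and take a weak limit. An ergodic measure $\mu$ is \emph{finitely determined} if, for each $t>0$, there are $\theta>0$ and a weak neighbourhood $\mathcal U$ of $\mu$ such that $\bar d(\mu,\nu)\leq t$ for all stationary $\nu\in\mathcal U$ with $h(\nu)>h(\mu)-\theta$.

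We use the following results of Ornstein and Weiss \cite[Part III]{OW}. See also \cite[Theorem 2.5]{Austin} for the first one, and \cite{Osada} for the application of the last two to point processes.

\begin{theo}[\cite{OW}]\label{th:OW}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A finitely determined measure on $\A^\Gamma$ is Bernoulli.
\item Consider an action of $\Gamma$ on a standard probability space whose $\sigma$-algebra is generated by an increasing sequence of invariant sub-$\sigma$-algebras. If the corresponding factors are all Bernoulli, then so is the action.
\item If the restriction to $\Z^d$ of an action of $\R^d$ is Bernoulli with infinite entropy, then this action of $\R^d$ is isomorphic to the translation action of a homogeneous Poisson process.
\end{enumerate}
\end{theo}

\section{Bernoulli property of negatively associated random fields}\label{sec:fields}

Let $\mu$ be the law of a stationary finite-valued NA field $Y$, and let $h:=h(\mu)$. By Lemma~\ref{lem:basic}, $\mu$ is ergodic, so that \eqref{eq:SM} holds. We say that $E\subset\A^W$ is \emph{$\epsilon$-thick} if
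$$E\subset T_\epsilon(W)\quad\text{and}\quad\mu_W(E)\geq e^{-\epsilon|W|}.$$
We define
$$\Delta_\epsilon(W):=\max\Big\{\frac{\dist(E,E')}{|W|}:\ E,E'\subset\A^W\text{ are $\epsilon$-thick}\Big\},\qquad
\Delta:=\inf_{\epsilon>0}\ \limsup_{W\to\infty}\Delta_\epsilon(W),$$
with $\max\emptyset=0$. Note that $0\leq\Delta\leq1$. In the proof below, the definition of $\Delta$ is used at two scales: as an upper bound on each tile of a tiling, and as a lower bound on a much larger window.

\begin{theo}\label{th:conc}
For every stationary finite-valued NA field, $\Delta=0$. Consequently, for each $t>0$ there is $\epsilon>0$ such that, for $W$ large, all $1$-Lipschitz functions $f:\A^W\to\R$ satisfy
\begin{equation}\label{eq:conc}
\mu_W\big(T_\epsilon(W)\cap\{|f-\mu_W(f)|>t|W|\}\big)\leq2e^{-\epsilon|W|}.
\end{equation}
In particular, $\sup_f\var(f(Y_W))=o(|W|^2)$, where the supremum is over all $1$-Lipschitz functions.
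\end{theo}

\begin{proof}
We fix $\eta\in(0,1/2)$ and show in three steps that $\Delta\leq152\eta$. The fourth step deduces \eqref{eq:conc}.

\medskip
\underline{First step: Choice of a tiling.} Choose $\gamma>0$ with $\limsup_W\Delta_\gamma(W)<\Delta+\eta$, and put $\theta:=\eta\gamma$. Then choose a tiling whose shapes are so invariant that every tile $S$ satisfies
\begin{enumerate}[label=(S\arabic*)]
\item $\Delta_\gamma(S)\leq\Delta+\eta$;\label{S1}
\item $\mu_S(T_\gamma(S)^c)\leq\eta/2$;\label{S2}
\item $H(\mu_S)\leq(h+\theta)|S|$;\label{S3}
\item $\theta|S|\geq2$ and $\eta\sqrt{|S|}\geq2Q$.\label{S4}
\end{enumerate}
Let $V$ be the largest size of a tile. To each tile we attach the probability measure with full support
\begin{equation}\label{eq:lambda}
\lambda_S:=(1-e^{-\gamma|S|})\,\mu_S+e^{-\gamma|S|}\,\mathrm{unif}_S,
\end{equation}
where $\mathrm{unif}_S$ is uniform on $\A^S$. By \ref{S4} we have $e^{-\gamma|S|}\leq1/2$, hence $\lambda_S\geq\mu_S/2$ and
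\begin{equation}\label{eq:cross}
\mu_S(-\log\lambda_S)\leq H(\mu_S)+\log2\leq(h+3\theta/2)|S|.
\end{equation}
Let $p:=\E[\sum_jY_{e,j}]$. By NA, $\var(s(Y_S))\leq Q^2|S|$, so that \ref{S4} also gives
\begin{equation}\label{eq:sum}
\E\big|s(Y_S)-p|S|\big|\leq\eta|S|/2.
\end{equation}

Now let $W$ be a window with $v:=|W|$ sites. Denote by $\Lambda_1,\dots,\Lambda_m$ the tiles contained in $W$, define $\Lambda_I$ and $\Lambda$ as in Theorem~\ref{th:compare}, and put $R:=W\setminus\Lambda$. We have $2m\leq\theta|\Lambda|$ by \ref{S4}, and $|R|=o(v)$. We take $W$ large enough that $|R|\leq\eta v$. For $I\subset[m]$, let
$$\pi_I:=\bigotimes_{i\in I}\lambda_{\Lambda_i},\qquad b_I(x):=\sum_{i\in I}|\Lambda_i|\,\one\{x_{\Lambda_i}\notin T_\gamma(\Lambda_i)\}.$$
By \ref{S1}, \ref{S2} and Lemma~\ref{lem:transport}, all probability measures $\nu,\nu'$ on $\A^{\Lambda_I}$ satisfy
\begin{equation}\label{eq:transport}
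\Tr(\nu,\nu')\leq(\Delta+\eta)|\Lambda_I|+\Psi_I(\nu)+\Psi_I(\nu'),\qquad
\Psi_I(\nu):=\nu(b_I)+\frac{\KL(\nu\|\pi_I)+2|I|}{\gamma}.
\end{equation}
Finally, let $\pi:=\pi_{[m]}\otimes\mathrm{unif}_R$, and let $G$ be the set of $x\in\A^W$ such that
\begin{equation}\label{eq:G}
b_{[m]}(x)\leq\eta v,\qquad-\log\pi(x)\leq(h+2\theta)v,\qquad\sum_{i=1}^m\big|s(x_{\Lambda_i})-p|\Lambda_i|\big|\leq\eta v.
\end{equation}
Apart from the constant $|R|\log|\A|=o(v)$ in the second one, the three left-hand sides are sums of $m\leq v$ non-negative functions of the tiles, bounded independently of $W$. By \ref{S2}, \eqref{eq:cross} and \eqref{eq:sum}, the expectations of these sums are at most $\eta v/2$, $(h+3\theta/2)v$ and $\eta v/2$. Lemma~\ref{lem:basic} thus provides $c>0$, independent of $W$, such that
\begin{equation}\label{eq:Gc}
\mu_W(G^c)\leq e^{-cv}\qquad\text{for $W$ large.}
\end{equation}

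\medskip
\underline{Second step: Flexible configurations.} Fix
$$0<\epsilon<\min\{\theta,\ c,\ 1/(32V)\}.$$
Let $E\subset\A^W$ be $\epsilon$-thick. For $x\in E\cap G$ and $I\subset[m]$, consider the section
$$E_I(x):=\big\{u\in\A^{\Lambda_I}:\ (u,x_{W\setminus\Lambda_I})\in E\cap G\big\}.$$
It describes all the ways of rewriting $x$ on $\Lambda_I$ without leaving $E\cap G$. We call $x$ \emph{flexible} if
$$\pi_I(E_I(x))\geq e^{-5\theta v}\qquad\text{for all }I\subset[m],$$
and we denote by $E_*$ the set of flexible elements of $E\cap G$.

The section $E_I(x)$ only depends on $x_{W\setminus\Lambda_I}$, and $\pi$ is a product measure. By Fubini's theorem, the elements of $E\cap G$ that violate the above inequality for a given $I$ have total $\pi$-measure at most $e^{-5\theta v}$. Since $2^m\leq e^{\theta v}$, we get $\pi((E\cap G)\setminus E_*)\leq e^{-4\theta v}$. On the other hand, each $x\in E\cap G$ belongs to $T_\epsilon(W)$ and satisfies \eqref{eq:G}, so
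$$\mu_W(x)\leq e^{-(h-\epsilon)v}\leq e^{3\theta v}\pi(x).$$
Hence $\mu_W((E\cap G)\setminus E_*)\leq e^{-\theta v}$. Together with \eqref{eq:Gc}, this shows that for $W$ large and for every $\epsilon$-thick set $E$,
\begin{equation}\label{eq:flex}
\mu_W(E_*)\geq e^{-\epsilon v}-e^{-cv}-e^{-\theta v}\geq\tfrac12e^{-\epsilon v}.
\end{equation}

\medskip
\underline{Third step: Self-improvement.} Let $E$ and $E'$ be $\epsilon$-thick. Since $|\Lambda|\geq v/2$ and $\epsilon<1/(32V)$, \eqref{eq:flex} gives, for $W$ large,
$$\mu_W(E_*)\,\mu_W(E'_*)\geq\tfrac14e^{-2\epsilon v}>e^{-v/(16V)}\geq e^{-|\Lambda|/(8V)}.$$
By Theorem~\ref{th:compare}, there are $x\in E_*$, $x'\in E'_*$ and $C\subset[m]$ such that $|\Lambda_C|\geq|\Lambda|/8$ and $x\leq x'$ on $\Lambda_C$. By \eqref{eq:order} and the last condition in \eqref{eq:G},
\begin{equation}\label{eq:onC}
\dist(x_{\Lambda_C},x'_{\Lambda_C})\leq s(x'_{\Lambda_C})-s(x_{\Lambda_C})\leq2\eta v.
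\end{equation}

We now rewrite $x$ and $x'$ on the other tiles. Let $I:=[m]\setminus C$, so that $|\Lambda_I|\leq7v/8$, and let
$$\nu:=\pi_I(\,\cdot\mid E_I(x)),\qquad\nu':=\pi_I(\,\cdot\mid E'_I(x')).$$
As $x$ is flexible, $\KL(\nu\|\pi_I)=-\log\pi_I(E_I(x))\leq5\theta v$. The first condition in \eqref{eq:G} shows that $b_I\leq\eta v$ on $E_I(x)$. Since $2|I|\leq\theta v$, we obtain
$$\Psi_I(\nu)\leq\eta v+6\theta v/\gamma=7\eta v,$$
and the same bound holds for $\nu'$. By \eqref{eq:transport}, there exist $u\in E_I(x)$ and $u'\in E'_I(x')$ with
\begin{equation}\label{eq:onI}
\dist(u,u')\leq\tfrac78(\Delta+\eta)v+14\eta v\leq\tfrac78\Delta v+15\eta v.
\end{equation}
The configurations $(u,x_{W\setminus\Lambda_I})$ and $(u',x'_{W\setminus\Lambda_I})$ belong to $E$ and $E'$ respectively. Adding \eqref{eq:onC}, \eqref{eq:onI} and $|R|\leq\eta v$, we find $\dist(E,E')\leq(\frac78\Delta+18\eta)v$. The required size of $W$ does not depend on $E$ and $E'$, so
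$$\Delta\leq\limsup_{W\to\infty}\Delta_\epsilon(W)\leq\tfrac78\Delta+18\eta.$$
Thus $\Delta\leq144\eta\leq152\eta$. As $\eta$ is arbitrary, $\Delta=0$.

\medskip
\underline{Fourth step: Concentration.} Given $t>0$, choose a new $\epsilon>0$ such that $\Delta_\epsilon(W)\leq t/2$ for $W$ large. Let $f$ be $1$-Lipschitz. By \eqref{eq:SM} and Lemma~\ref{lem:levels}, there are two values $a,b$ of $f$ with $a-b\leq t|W|/2$ and
$$\mu_W\big(T_\epsilon(W)\setminus\{b\leq f\leq a\}\big)\leq2e^{-\epsilon|W|}.$$
By \eqref{eq:SM} again, the probability that $b\leq f\leq a$ tends to $1$ uniformly in $f$. The oscillation of $f$ is at most $|W|$, so $\mu_W(f)$ lies within $o(|W|)$ of $[b,a]$, uniformly in $f$. This proves \eqref{eq:conc}. The statement about the variance follows from \eqref{eq:conc}, \eqref{eq:SM} and $|f-\mu_W(f)|\leq|W|$.
\end{proof}

We come to the main result. It needs no moment assumption.

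\begin{theo}\label{th:main}
Every stationary NA random field on a countably infinite amenable group is Bernoulli.
\end{theo}

\begin{proof}
\underline{First step: Finite-valued fields.} We check that $\mu$ is finitely determined. Fix $\eta\in(0,1/2)$, and take $\gamma$, $\theta$ and the tiling from the first step of the previous proof. Let $\mathcal U$ be the set of stationary measures $\nu$ such that, for each of the finitely many shapes $S$,
$$\nu_S(T_\gamma(S)^c)<\eta\quad\text{and}\quad\nu_S(-\log\lambda_S)<(h+2\theta)|S|.$$
Here $T_\gamma(S)$ and $\lambda_S$ are still those defined from $\mu$. By \ref{S2} and \eqref{eq:cross}, $\mathcal U$ is a weak neighbourhood of $\mu$.

Let $\nu\in\mathcal U$ satisfy $h(\nu)>h-\theta$. Since $|R|=o(|W|)$, the ratio $H(\nu_\Lambda)/|\Lambda|$ tends to $h(\nu)$ as $W\to\infty$. Therefore, for $W$ large,
$$\KL(\nu_\Lambda\|\pi_{[m]})=\sum_{i=1}^m\nu_{\Lambda_i}(-\log\lambda_{\Lambda_i})-H(\nu_\Lambda)\leq3\theta|\Lambda|.$$
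As $2m\leq\theta|\Lambda|$, this gives $\Psi_{[m]}(\nu_\Lambda)\leq\eta|\Lambda|+4\theta|\Lambda|/\gamma=5\eta|\Lambda|$. The same bound applies to $\mu$ itself. Since $\Delta=0$, \eqref{eq:transport} yields
$$\Tr(\mu_W,\nu_W)\leq\Tr(\mu_\Lambda,\nu_\Lambda)+|R|\leq11\eta|W|+o(|W|).$$
By \eqref{eq:dbar}, $\bar d(\mu,\nu)\leq11\eta$. So $\mu$ is finitely determined, and it is Bernoulli by Theorem~\ref{th:OW}(i).

\medskip
\underline{Second step: Real-valued fields.} For $k\geq1$ and $y\in\R$, let $\varphi_k(y)$ be the number of points of $2^{-k}\Z\cap[-k,k]$ that are at most $y$. The function $\varphi_k$ is increasing, so $(\varphi_k(Y_{g,j}))_{g,j}$ is a stationary finite-valued NA field. It is Bernoulli by the first step. The $\sigma$-algebras of these fields increase with $k$ and generate that of $Y$. We conclude by Theorem~\ref{th:OW}(ii).
\end{proof}

\section{Application to point processes}\label{sec:PP}

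\subsection{Isomorphism with the Poisson process}

Let $\Omega$ be the space of locally finite subsets of $\R^d$. A point process is a random element $X$ of $\Omega$, and $N(A)$ is its number of points in $A$. It is NA if $(N(A_1),\dots,N(A_k))$ is NA for all pairwise disjoint bounded Borel sets $A_1,\dots,A_k$. It is stationary if its law is invariant under the translations of $\R^d$.

\begin{theo}\label{th:PP}
Let $X$ be a stationary NA point process on $\R^d$ that is not almost surely empty. Then $X$ is isomorphic to a homogeneous Poisson process $\Pi$. In other words, there is a measurable map $\Phi:\Omega\to\Omega$, injective on a set of full Poisson measure, such that $\Phi(\Pi)$ has the law of $X$ and, for all $u\in\R^d$, almost surely $\Phi(\Pi+u)=\Phi(\Pi)+u$.
\end{theo}

\begin{proof}
As in \cite{Osada}, we pass to a sequence of lattice fields. For $k\geq0$, $g\in\Z^d$ and $j\in\{0,\dots,2^k-1\}^d$, put
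\begin{equation}\label{eq:Yk}
Y^{(k)}_{g,j}:=\one\big\{N\big(g+2^{-k}(j+[0,1)^d)\big)\geq1\big\}.
\end{equation}
Each $Y^{(k)}$ is a stationary NA field on $\Z^d$, so it is Bernoulli by Theorem~\ref{th:main}. A cube is occupied if and only if one of its subcubes is, so $Y^{(k)}$ is a function of $Y^{(k+1)}$. The number of points in a dyadic cube is the limit of its number of occupied subcubes, so these fields generate the $\sigma$-algebra of $X$. By Theorem~\ref{th:OW}(ii), the action of $\Z^d$ on $X$ is Bernoulli.

It remains to show that its entropy is infinite. Let $p_k:=\PP(N([0,2^{-k})^d)\geq1)$. Since $X$ is stationary and not almost surely empty, $2^{kd}p_k\geq p_0>0$. Moreover $p_k\to\PP(0\in X)=0$. By \eqref{eq:prod},
$$\PP(Y^{(k)}_W=y)\leq\PP(Y^{(k)}_W\geq y)\leq p_k^{s(y)}.$$
Taking logarithms and expectations, the entropy of the field $Y^{(k)}$ is at least
$$2^{kd}p_k\log(1/p_k)\geq p_0\log(1/p_k),$$
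which tends to infinity. Theorem~\ref{th:OW}(iii) concludes the proof.
\end{proof}

Here are some direct consequences of Theorems~\ref{th:main} and~\ref{th:PP}.
\begin{itemize}
\item[i)] Any two non-empty stationary NA point processes on $\R^d$ are isomorphic. They are mixing of all orders, and every stationary object built from them by a translation equivariant rule, such as a tessellation or a geometric graph, is a factor of a Poisson process.
\item[ii)] A DPP whose kernel defines a hermitian, locally trace class operator with spectrum in $[0,1]$ is NA \cite{Ghosh,Lyons}. Theorem~\ref{th:PP} therefore contains the theorem of \cite{Osada}. Only the law has to be translation invariant, and not the kernel, as is the case for the Ginibre process.
\item[iii)] For fields with values in a fixed set $\{0,\dots,q\}$, NA passes to weak limits, which is false for the Bernoulli property in general. Thus any stationary weak limit of NA measures on finite boxes or tori is Bernoulli, without any estimate on the finite systems. For example, NA of the random cluster model with cluster weight less than $1$, a conjecture discussed in \cite{Pemantle}, would imply the Bernoulli property of all its limits along tori.
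\end{itemize}

\subsection{Law of large numbers for Lipschitz functionals}

Let $W_n:=[0,n)^d$. We denote by $\mathcal L_n$ the class of measurable functions $f$ on the finite subsets of $W_n$ such that, for all finite $\omega\subset W_n$ and all $x,y\in W_n\setminus\omega$,
$$|f(\omega\cup\{x\})-f(\omega)|\leq1\quad\text{and}\quad|f(\omega\cup\{x\})-f(\omega\cup\{y\})|\leq|x-y|.$$
The first condition bounds the seminorm used in \cite{PDL}. These functionals need not be sums of local terms or translation invariant, and no relation is required between different values of $n$. The ergodic theorem therefore says nothing about them.

\begin{corr}\label{cor:LLN}
Every stationary NA point process $X$ on $\R^d$ has a finite intensity and satisfies
$$\sup_{f\in\mathcal L_n}\E\big|f(X\cap W_n)-\E[f(X\cap W_n)]\big|=o(n^d).$$
\end{corr}

\begin{proof}
With the notation \eqref{eq:Yk}, the variables $N_k:=\sum_jY^{(k)}_{0,j}$ increase to $N([0,1)^d)$, and $\var(N_k)\leq\E[N_k]$ by NA. If $\E[N_k]$ tended to infinity, Chebyshev's inequality would contradict local finiteness. So the intensity $\rho=\lim_k\E[N_k]$ is finite.

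Let $X_k$ be the set of centres of the occupied cubes of side $2^{-k}$. It is obtained from $X$ by deleting all points but one in each occupied cube, and moving the remaining point to the centre. Hence, for $f\in\mathcal L_n$,
$$\E|f(X\cap W_n)-f(X_k\cap W_n)|\leq\delta_kn^d,\qquad\delta_k:=\rho-\E[N_k]+2^{-k}\sqrt d\,\rho.$$
Moreover, $f(X_k\cap W_n)$ is a $2^{kd}$-Lipschitz function of the restriction of $Y^{(k)}$ to $\{0,\dots,n-1\}^d$. By Theorem~\ref{th:conc}, for fixed $k$ its variance is $o(n^{2d})$ uniformly in $f$. The supremum in the statement is thus at most $2\delta_kn^d+o(n^d)$, and $\delta_k\to0$.
\end{proof}

Pemantle and Peres \cite{PP} proved Gaussian concentration of Lipschitz functionals for strongly Rayleigh measures, and recorded a conjecture of Mossel on its extension to binary NA vectors. Theorem~\ref{th:conc} and Corollary~\ref{cor:LLN} do not decide that conjecture. They use stationarity, they concern deviations of volume order, and their proof gives no rate. We do not know whether the set $T_\epsilon(W)$ can be removed from \eqref{eq:conc}.

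\subsection{Discussion of the assumptions}

\begin{itemize}
\item The sign of the association matters. A mixed Poisson process with a non-constant random intensity is positively associated and not ergodic. Assuming mixing does not help. The Riesz product $\prod_{k\geq1}(1+k^{-1/2}\cos(4^kt))$ is a singular measure whose Fourier coefficients are non-negative and tend to $0$ \cite[Chapter V]{Zygmund}. The Gaussian sequence with this spectral measure is mixing, and it is positively associated \cite{Pitt}. It is not Bernoulli, because centred square integrable functions of a Bernoulli shift have an absolutely continuous spectral measure. Our argument does not settle the case of positively associated fields with summable covariances.

\item NA cannot be replaced by a sign condition on the correlations of boundedly many variables. For each $k$ there are non-trivial mixing sequences with zero entropy in which any $k$ variables are independent \cite{Flaminio}.

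\item Amenability cannot be dropped from Theorem~\ref{th:main}, as the next proposition shows. It applies for instance to $\mathrm{SL}_3(\Z)$ and is proved in Appendix~\ref{app:T}. The field constructed there is still a factor of an i.i.d.\ field.
\end{itemize}

\begin{prop}\label{prop:T}
On every countably infinite group with Kazhdan's property (T), there is a stationary integer-valued NA field that is not Bernoulli.
\end{prop}

\appendix

\section{Proof of Proposition~\ref{prop:T}}\label{app:T}

We start from a known non-Bernoulli example, the gradient of i.i.d.\ bits, and store it in the parities of an NA field. The obstruction is the theorem of Popa and Sasyk \cite{PS}: for a Bernoulli action of an infinite group with property (T), every measurable cocycle $c(k,y)$ with values in the unit circle has the form $\chi(k)u(k\cdot y)/u(y)$, where $\chi$ is a character and $|u|=1$. Negative association will come from the following lemma, in which $\nabla f(z):=f(z+\mathbf 1)-f(z-\mathbf 1)$ and $\mathbf 1=(1,\dots,1)$.

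\begin{lem}\label{lem:gadget}
For each $w\geq1$ there is a random vector $Z\in\Z^w$ such that
$$\cov(f_1(Z),f_2(Z))\leq-\E[\nabla f_1(Z)\,\nabla f_2(Z)]$$
for all bounded increasing functions $f_1,f_2$ depending on disjoint sets of coordinates.
\end{lem}

\begin{proof}
Let $M:=16w$ and $\kappa:=1/(2w^2)$. Under $\PP_0$, let the $Z_i$ be independent with mass function $\phi(t)\propto e^{-|t-1/2|/M}$ on $\Z$, and let $\psi_i:=\operatorname{sign}(Z_i-1/2)$. We define $\PP$ by its density $1-\kappa\sum_{i<j}\psi_i\psi_j\in[0,2]$ with respect to $\PP_0$. For $f$ bounded and increasing, put
$$\ell(f):=\sum_i\E_0[f\psi_i],\qquad r(f):=\sum_{i<j}\E_0[f\psi_i\psi_j].$$
The conditional expectation of $f\psi_i$ given the coordinates other than $Z_i$ is non-negative under $\PP_0$. So $|\E_0[f\psi_i\psi_j]|\leq\E_0[f\psi_i]$ for $j\neq i$, and $|r(f)|\leq w\,\ell(f)$. Expanding the density, we get
\begin{equation}\label{eq:FGM}
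\cov(f_1,f_2)=-\kappa\,\ell(f_1)\ell(f_2)-\kappa^2r(f_1)r(f_2)\leq-\frac{\ell(f_1)\ell(f_2)}{4w^2}.
\end{equation}
Let $D_if(z):=f(z)-f(z-e_i)$, where $e_i$ is the $i$th basis vector. For all $t\in\Z$,
$$\E_0[\psi_i\one\{Z_i\geq t\}]=\min\{\PP_0(Z_i\geq t),\PP_0(Z_i<t)\}\geq Me^{-1/M}\phi(t).$$
Summation by parts then gives $\E_0[f\psi_i]\geq Me^{-1/M}\E_0[D_if]$. Next, $\nabla f(z)$ is a telescoping sum of terms $D_if(z+z')$ with $z'\in\{-1,0,1\}^w$, in which each index $i$ appears twice. A shift by $z'$ changes the mass function of $\PP_0$ by a factor at most $e^{w/M}$. Hence
$$\E_0[\nabla f]\leq2e^{(w+1)/M}\ell(f)/M\leq2e\,\ell(f)/M.$$
By independence under $\PP_0$,
$$\E[\nabla f_1\nabla f_2]\leq2\,\E_0[\nabla f_1]\,\E_0[\nabla f_2]\leq\frac{8e^2}{M^2}\,\ell(f_1)\ell(f_2)\leq\frac{\ell(f_1)\ell(f_2)}{4w^2},$$
and \eqref{eq:FGM} concludes the proof.
\end{proof}

Let $\Gamma$ be countably infinite with property (T). It has a finite generating set $J$, with $e\notin J$. Let $(\xi_g)_{g\in\Gamma}$ be i.i.d.\ fair bits. Independently, let $Z_g=(Z^+_{g,j},Z^-_{g,j})_{j\in J}$, $g\in\Gamma$, be independent copies of the vector of Lemma~\ref{lem:gadget} with $w=2|J|$. We consider the stationary field
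$$Y_{g,j}:=\one\{\xi_g\neq\xi_{jg}\}+2Z^+_{g,j}+2Z^-_{jg,j}.$$

\begin{itemize}
\item \underline{$Y$ is NA.} Let $F_1,F_2$ be bounded increasing functions of disjoint finite subfamilies of $Y$. Reveal one after the other the finitely many pairs $(\xi_g,Z_g)$ on which they depend. Then $\cov(F_1,F_2)$ is the sum of the expected conditional covariances of the increments of the two Doob martingales. Fix $g$ and the pairs revealed before it. The next values of the martingales are functions $\varphi_l(\xi_g,Z_g)$, $l=1,2$. They are increasing in $Z_g$. They depend on disjoint sets of coordinates of $Z_g$, since each coordinate enters only one variable of $Y$. Changing $\xi_g$ changes only the variables in which $Z_g$ appears, each by at most $1$, so that
$$\varphi_l(a,z-\mathbf 1)\leq\varphi_l(a',z)\leq\varphi_l(a,z+\mathbf 1)\qquad\text{for all bits }a,a'.$$
With $f_l:=(\varphi_l(0,\cdot)+\varphi_l(1,\cdot))/2$, this gives $|\varphi_l(1,z)-\varphi_l(0,z)|\leq\nabla f_l(z)$. The conditional covariance is therefore at most
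$$\cov(f_1(Z),f_2(Z))+\tfrac14\E[\nabla f_1(Z)\nabla f_2(Z)],$$
which is non-positive by Lemma~\ref{lem:gadget}.

\item \underline{$Y$ is not Bernoulli.} Since $J$ generates $\Gamma$, the sign $c(k,Y):=(-1)^{\xi_k-\xi_e}$ is determined by the parities of $Y$, and it is a cocycle. If $Y$ were Bernoulli, we could write $c(k,Y)=\chi(k)u(k\cdot Y)/u(Y)$. Then $\zeta:=(-1)^{\xi_e}/u(Y)$ would be an eigenfunction of the shift of the i.i.d.\ family $(\xi_g,Z_g)_g$, hence a constant of modulus $1$. But flipping all the bits preserves the law of this family, leaves $Y$ unchanged and turns $\zeta$ into $-\zeta$. This contradiction completes the proof.\qed
\end{itemize}

\section{Auxiliary results}

The first lemma is standard; see for instance \cite{DR} for Hoeffding's inequality under NA.

\begin{lem}\label{lem:basic}
Let $Y$ be a finite-valued NA field.
\begin{enumerate}[label=(\roman*)]
\item Let $\Lambda_1,\dots,\Lambda_m$ be disjoint sets with at most $V$ sites each, and let $\varphi_i:\A^{\Lambda_i}\to[0,M]$ be arbitrary functions. Then, for all $t>0$,
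$$\PP\Big(\sum_{i=1}^m\big(\varphi_i(Y_{\Lambda_i})-\E[\varphi_i(Y_{\Lambda_i})]\big)\geq t\Big)\leq2\exp\Big(-\frac{t^2}{2mM^2(QV+1)^2}\Big).$$
\item If $Y$ is stationary, then it is ergodic.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\varphi_i=(\varphi_i+Ms)+(-Ms)$. The first function is increasing, the second is decreasing, and each has oscillation at most $M(QV+1)$. By \eqref{eq:prod}, the Laplace transform of each of the two resulting sums is bounded by its value for independent terms. Hoeffding's bound, applied to each sum at level $t/2$, gives (i).

For (ii), let $f$ be an increasing function of $Y_S$, with $S$ finite. For each $k$, at most $|S|^2$ elements $k'$ satisfy $Sk\cap Sk'\neq\emptyset$, and $\cov(f(k\cdot Y),f(k'\cdot Y))\leq0$ for all the others. So the average of $f(k\cdot Y)$ over $k\in W$ has variance $O(1/|W|)$. It follows that every invariant square integrable function is uncorrelated with $f$. By the above decomposition, such functions $f$ span a dense subspace of $L^2$. Invariant functions are therefore constant.
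\end{proof}

The last two lemmas use the notation of Section~\ref{sec:fields}, but not NA.

\begin{lem}\label{lem:levels}
Assume that $\mu_W(T_\epsilon(W))\geq e^{-\epsilon|W|}$, and let $f:\A^W\to\R$ be $1$-Lipschitz. There are two values $a,b$ of $f$ such that $a-b\leq\Delta_\epsilon(W)|W|$, and such that both $T_\epsilon(W)\cap\{f>a\}$ and $T_\epsilon(W)\cap\{f<b\}$ have $\mu_W$-measure less than $e^{-\epsilon|W|}$.
\end{lem}

\begin{proof}
Let $a$ be the largest value of $f$ for which $E:=T_\epsilon(W)\cap\{f\geq a\}$ is $\epsilon$-thick, and let $b$ be the smallest value for which $E':=T_\epsilon(W)\cap\{f\leq b\}$ is $\epsilon$-thick. They exist because $T_\epsilon(W)$ is $\epsilon$-thick. The bounds on the measures follow from this choice, and $a-b\leq\dist(E,E')\leq\Delta_\epsilon(W)|W|$.
\end{proof}

\begin{lem}\label{lem:transport}
Let $\gamma>0$ and $D\geq0$. Let $(\Lambda_i)_{i\in I}$ be finitely many disjoint finite sets such that $\Delta_\gamma(\Lambda_i)\leq D$ and $\mu_{\Lambda_i}(T_\gamma(\Lambda_i))\geq e^{-\gamma|\Lambda_i|}$ for all $i$. Define $\lambda_{\Lambda_i}$ by \eqref{eq:lambda} and $\Psi_I$ as in \eqref{eq:transport}. Then all probability measures $\nu,\nu'$ on $\A^{\Lambda_I}$ satisfy
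$$\Tr(\nu,\nu')\leq D|\Lambda_I|+\Psi_I(\nu)+\Psi_I(\nu').$$
\end{lem}

\begin{proof}
Consider first a single set $S$. Let $f$ be $1$-Lipschitz, and take $a,b$ from Lemma~\ref{lem:levels} with $\epsilon=\gamma$. The set $U:=T_\gamma(S)\cap\{f>a\}$ satisfies $\lambda_S(U)\leq2e^{-\gamma|S|}$. The relative entropy is at least that of the partition $\{U,U^c\}$, so if $U$ is non-empty,
$$\KL(\nu\|\lambda_S)\geq\nu(U)\log\frac1{\lambda_S(U)}-\log2\geq\gamma|S|\,\nu(U)-2.$$
The resulting bound on $\nu(U)$ is trivial if $U$ is empty. Since $f\leq a+|S|$,
$$\nu(f)\leq a+|S|\,\nu(f>a)\leq a+|S|\,\nu(T_\gamma(S)^c)+\frac{\KL(\nu\|\lambda_S)+2}{\gamma}.$$
In the same way, $\nu'(f)$ is at least $b$ minus the corresponding two terms for $\nu'$. As $a-b\leq D|S|$, Kantorovich duality proves the lemma for one set.

In general, order $I$ and build a coupling $(x,x')$ of $\nu$ and $\nu'$ one set at a time, as in \cite{Marton}. Given the values $x_{<i}$ and $x'_{<i}$ on the earlier sets, draw $(x_{\Lambda_i},x'_{\Lambda_i})$ from an optimal coupling of the conditional laws $\nu_i(\cdot\mid x_{<i})$ and $\nu'_i(\cdot\mid x'_{<i})$. Apply the case of one set to these two laws, take expectations and sum over $i$. The terms involving $T_\gamma(\Lambda_i)^c$ add up to $\nu(b_I)$ and $\nu'(b_I)$. By the chain rule, the relative entropies add up to $\KL(\nu\|\pi_I)$ and $\KL(\nu'\|\pi_I)$.
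\end{proof}

\end{document}
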